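\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\begin{document}

\title[Wang's conjecture: optimal dimension and sharp trace inequality]{Positive harmonic functions on manifolds with strictly convex boundary: the optimal dimension and the sharp trace inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimensions in which some case of Wang's Liouville conjecture holds on all compact manifolds with nonnegative Ricci curvature and strictly convex boundary. They are exactly $3\le n\le 9$. In these dimensions we enlarge the parameter range obtained by Cai. For $n\ge10$ we construct counterexamples for every exponent and every value of the parameter.

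Under nonnegative sectional curvature, and on warped products, we prove the conjectured sharp Sobolev trace inequality in all dimensions and for all exponents, and we classify its extremals. The proof uses a needle decomposition to reduce the problem to a two-point inequality. It also gives a Liouville theorem valid in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

Wang \cite{Wan21} proposed the following boundary counterpart of the rigidity theorem of Bidaut-V\'eron and V\'eron \cite{BVV91}. Throughout, $(M^n,g)$ is a compact connected manifold of dimension $n\ge3$ with smooth nonempty boundary, outer unit normal $\nu$ and second fundamental form $\Pi$.

\begin{conjecture}[Wang, \cite{Wan21}]\label{conj}
Assume $\Ric\ge0$, $\Pi\ge1$, $1<q\le\frac n{n-2}$ and $0<\lambda\le\frac1{q-1}$. Then a positive solution of
\begin{equation}\label{eq}
\begin{cases}\Delta u=0&\text{in }M,\\ \frac{\partial u}{\partial\nu}+\lambda u=u^q&\text{on }\partial M\end{cases}
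\end{equation}
is constant, unless $M$ is the unit ball $\mathbb B^n$, $q=\frac n{n-2}$, $\lambda=\frac{n-2}2$, and $u$ is a multiple of
\begin{equation}\label{model}
\big(|\xi|^2|x|^2-2\langle x,\xi\rangle+1\big)^{-\frac{n-2}2},\qquad |\xi|<1.
\end{equation}
\end{conjecture}

Up to a constant factor, \eqref{eq} is the Euler--Lagrange equation of
\[
Q_{q,\lambda}(u)=\frac{\int_M|\nabla u|^2+\lambda\int_{\partial M}u^2}{\big(\int_{\partial M}|u|^{q+1}\big)^{2/(q+1)}}.
\]
A main motivation for the conjecture is that it would give the sharp Sobolev trace inequality
\begin{equation}\label{sob}
|\partial M|^{\frac{q-1}{q+1}}\Big(\int_{\partial M}|u|^{q+1}\Big)^{\frac2{q+1}}\le(q-1)\int_M|\nabla u|^2+\int_{\partial M}u^2,
\end{equation}
which on $\mathbb B^n$ is due to Escobar \cite{Esc88} and Beckner \cite{Bec93}.

On $\mathbb B^n$ the conjecture is true, by Escobar \cite{Esc90} and Gu--Li \cite{GL25}. Guo--Hang--Wang \cite{GHW21} proved it when $\Sec\ge0$, $n\le8$ and $q\le\frac{4n}{5n-9}$. For the Ricci curvature, put
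\[
q_-(n)=\frac{n+1+\sqrt{(5n-1)(n-1)}}{4(n-2)},\qquad q_+(n)=\frac{\sqrt{(3n-5)(n-1)}-n+3}{n-2}.
\]

\begin{theorem}[Cai, {\cite[Theorem 2]{Cai25}}]\label{thm:cai}
If $\Ric\ge0$ and $\Pi\ge1$, then positive solutions of \eqref{eq} are constant in each of the following cases:
\begin{enumerate}
\item $n\le7$, $1<q\le\frac{3n}{4(n-2)}$ and $0<\lambda\le\min\{\frac1{2(q-1)},\frac{3(n-1)}{2q}\}$;
\item $n\le9$, $1<q\le q_-(n)$ and $0<\lambda\le\min\{\frac1{2(q-1)},\frac{6q+1}{2q+1}\frac{n-1}{2q}\}$.
\end{enumerate}
\end{theorem}

Conjecture \ref{conj} is now known to be false as stated. Sun--Wang--Wang \cite{SWW26}, and Girouard--H\'eli\`ere \cite{GH26} for $n=3$, found metrics with $\Ric>0$, $\Pi>1$ and first nonzero Steklov eigenvalue $\sigma_1<1$. Jiang--Sun \cite{JS26} observed that these carry nonconstant solutions when $q<\frac n{n-2}$ and $\lambda(q-1)>\sigma_1$. They also constructed counterexamples among convex Euclidean domains, for $(q,\lambda)$ near $(\frac n{n-2},\frac{n-2}2)$. In all these examples $\lambda(q-1)>\frac12$. They leave open whether Theorem \ref{thm:cai} extends to all $n$ and $q$ when $\lambda$ is small, and whether \eqref{sob} holds when $\Sec\ge0$. We answer both questions.

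We begin by removing the second bound on $\lambda$ from Theorem \ref{thm:cai}.

\begin{theorem}\label{thm:pos}
Assume $\Ric\ge0$, $\Pi\ge1$ and $3\le n\le9$. If $1<q\le q_-(n)$ and $0<\lambda\le\frac1{2(q-1)}$, then every positive solution of \eqref{eq} is constant.
\end{theorem}

The restriction $n\le9$ arises from a discriminant in the proof. Our first main result shows that it is nevertheless optimal.

\begin{theorem}\label{thm:neg}
Let $n\ge3$, $\max\{1,q_+(n)\}<q\le\frac n{n-2}$ and $\lambda>0$. For every $\eta\in(0,1)$ the closed $n$-ball carries a smooth metric with $\Ric>0$ and $\Pi>1$ for which $\inf Q_{q,\lambda}<\eta\,Q_{q,\lambda}(1)$ and \eqref{eq} has a nonconstant positive solution.

In particular, if $n\ge10$, then Conjecture \ref{conj} fails for every pair $(q,\lambda)$ in its range.
\end{theorem}

\begin{remark}
Some comments on the ranges are in order.
\begin{itemize}
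\item We have $q_+(n)<\frac n{n-2}$ for all $n\ge3$, and $q_+(n)\le1$ exactly when $n\ge10$. So a Liouville theorem under $\Ric\ge0$ and $\Pi\ge1$ exists, for some $(q,\lambda)$, if and only if $n\le9$. In no dimension does it reach the critical exponent, however small $\lambda$ is.
\item Since $\eta$ is arbitrary, for $q$ as in Theorem \ref{thm:neg} inequality \eqref{sob} fails even after its right side is multiplied by any constant $C(n,q)$.
\item The range of $\lambda$ in Theorem \ref{thm:pos} is unbounded as $q\to1$, unlike that in Theorem \ref{thm:cai}. According to \cite[Remark 1.2]{Cai25}, Shouman independently obtained almost the same result as Theorem \ref{thm:cai}, and a logarithmic Sobolev type inequality. We have not seen that work, and compare Theorem \ref{thm:pos} only with \cite{Cai25}.
\item We do not settle the interval $q_-(n)<q\le q_+(n)$, nor the best bound on $\lambda$, for $n\le9$. The approximate values are
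\[
\begin{array}{c|cccccccc}
n&3&4&5&6&7&8&9&10\\\hline
q_-&2.323&1.569&1.316&1.190&1.114&1.063&1.027&1\\
q_+&2.828&1.791&1.442&1.266&1.160&1.089&1.038&1
\end{array}
\]
\end{itemize}
\end{remark}

The second part of the paper concerns the two other classes in which the conjecture has been studied:
\begin{itemize}
\item[(S)] $\Sec\ge0$ and $\Pi\ge1$;
\item[(W)] $(M,g)=([0,R]\times\mathbb S^{n-1},dr^2+\rho(r)^2g_{\mathbb S^{n-1}})$ is a smooth warped product with $\rho(0)=0$, $\Ric\ge0$ and $\Pi\ge1$.
\end{itemize}
Our second main result is that in both classes the full conjecture is true for minimizers.

\begin{theorem}\label{thm:sob}
Assume {\rm(S)} or {\rm(W)}, and let $n\ge3$ and $1<q\le\frac n{n-2}$. Then \eqref{sob} holds for all $u\in H^1(M)$. For $0<\lambda\le\frac1{q-1}$ every minimizer of $Q_{q,\lambda}$ is constant, unless $M=\mathbb B^n$, $q=\frac n{n-2}$, $\lambda=\frac{n-2}2$ and the minimizer is a multiple of \eqref{model}.
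\end{theorem}

\begin{remark}
Under (S), inequality \eqref{sob} was known for $n\le8$ and $q\le\frac{4n}{5n-9}$ \cite{GHW21}. Under (W), Cai \cite[Theorem 5]{Cai25} classified the minimizers when $\rho'(R)>\frac{n-2}{n-1}$, in smaller ranges of $q$ and $\lambda$. In Theorem \ref{thm:sob}, minimizers cannot be replaced by arbitrary solutions under (S), by \cite{JS26}. Nor can (S) be weakened to $\Ric\ge0$, $\Pi\ge1$, by \cite{SWW26} or Theorem \ref{thm:neg}.
\end{remark}

In contrast with Theorem \ref{thm:neg}, these classes admit a Liouville theorem in every dimension.

\begin{theorem}\label{thm:all}
Assume {\rm(S)} or {\rm(W)}, and let $n\ge3$. If $1<q\le\frac{n-1}{n-2}$ and $0<\lambda\le\frac1{2(q-1)}$, then every positive solution of \eqref{eq} is constant.
\end{theorem}

For $n\ge5$ this range of $q$ exceeds those of \cite{GHW21} and Theorem \ref{thm:pos}. Under (W), Theorem \ref{thm:all} complements \cite[Theorem 4]{Cai25}, which requires $\rho'(R)>\frac{n-2}{n-1}$. We do not decide the full Conjecture \ref{conj} under (W).

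Theorem \ref{thm:pos} uses the integration by parts of \cite{Cai25}, with multipliers that are not powers of $u$. The manifolds in Theorem \ref{thm:neg} collapse to an interval, with long thin cigars as fibers. A conformal factor converts spare Ricci curvature into convexity of the boundary. (The examples of \cite{SWW26} are also conformal deformations, but they stay close to $\mathbb B^n$.)

For Theorems \ref{thm:sob} and \ref{thm:all} we apply Klartag's needle decomposition \cite{Kla17}, which descends from the method of Payne--Weinberger \cite{PW60}, to a function concentrated near $\partial M$. Each needle sees the boundary only at its two ends. The masses there are controlled by the weight function of Xia--Xiong \cite{XX24}, whose bound $\sigma_1\ge1$ is the linearization of \eqref{sob}. For other recent work on Steklov bounds for convex domains, see \cite{St26}.

Theorems \ref{thm:pos}, \ref{thm:neg}, \ref{thm:sob} and \ref{thm:all} are proved in Sections \ref{s2}, \ref{s3}, \ref{s4} and \ref{s5}, respectively.

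\section{The proof of Theorem \ref{thm:pos}}\label{s2}

After dividing $u$ by $\lambda^{1/(q-1)}$, the boundary condition in \eqref{eq} becomes
\begin{equation}\label{norm}
\frac{\partial u}{\partial\nu}=G(u),\qquad G(s):=\lambda(s^q-s).
\end{equation}
Put $\mu=\lambda(q-1)\le\frac12$, and note that $G'(s)=qG(s)/s+\mu$.

\begin{proof}[Proof of Theorem \ref{thm:pos}]
\step1 Let $\varphi>0$ and $\psi$ be continuous, piecewise smooth functions on $(0,\infty)$. Consider the Lipschitz vector field
\[
X=\varphi(u)\nabla_{\nabla u}\nabla u+\psi(u)|\nabla u|^2\nabla u .
\]
Since $\nabla^2u$ is trace free, $|\nabla^2u|^2\ge\frac n{n-1}\nabla^2u(e,e)^2$ for every unit vector $e$. By the Bochner formula, almost everywhere
\begin{align*}
\operatorname{div}X&=\varphi\big(|\nabla^2u|^2+\Ric(\nabla u,\nabla u)\big)+(\varphi'+2\psi)\nabla^2u(\nabla u,\nabla u)+\psi'|\nabla u|^4\\
&\ge\Big(\psi'-\frac{n-1}{4n}\frac{(\varphi'+2\psi)^2}{\varphi}\Big)|\nabla u|^4.
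\end{align*}
Let $f=u|_{\partial M}$ and let $H\ge n-1$ be the mean curvature. On $\partial M$,
\[
\nabla^2u(\nabla u,\nu)=G'|\nabla f|^2-\Pi(\nabla f,\nabla f)-G\Delta f-HG^2.
\]
Integrating the term $\varphi G\Delta f$ by parts, we get
\[
\int_{\partial M}\langle X,\nu\rangle\le\int_{\partial M}\Big[(2\mu-1)\varphi+\Big(\frac{2q\varphi}f+\varphi'+\psi\Big)G\Big]|\nabla f|^2+\big[\psi G-(n-1)\varphi\big]G^2.
\]
Suppose that, for $s>0$,
\begin{equation}\label{mult}
4n\varphi\psi'\ge(n-1)(\varphi'+2\psi)^2,\qquad\Big(\frac{2q\varphi}s+\varphi'+\psi\Big)G\le0,\qquad\psi G<(n-1)\varphi.
\end{equation}
Then the divergence theorem forces $G(f)\equiv0$. Hence $f\equiv1$ and $u\equiv1$. It remains to find $\varphi$ and $\psi$.

\step2 As in \cite{Cai25}, take
\begin{equation}\label{power}
\kappa=\frac{2q(2q+1)}{6q+1},\qquad\varphi=s^{\kappa-2q},\qquad\psi=-\kappa s^{\kappa-2q-1}.
\end{equation}
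The second condition in \eqref{mult} is then an equality. The first reads $4n\kappa(2q+1-\kappa)\ge(n-1)(2q+\kappa)^2$. This is equivalent to $4(n-2)q^2-2(n+1)q-n\le0$, that is, to $q\le q_-(n)$. Finally, $\psi G/\varphi=\kappa\lambda(1-s^{q-1})$. So the third condition holds for $s\ge1$, and it holds for all $s$ if $\kappa\lambda\le n-1$.

\step3 Suppose $\kappa\lambda>n-1$. Then $2(n-1)(q-1)<\kappa\le\frac67q$, so $\frac1q>1-\frac3{7(n-1)}$. Therefore
\[
b:=\frac1\kappa-1+\frac1n>\frac16-\frac1{2(n-1)}+\frac1n>\frac16.
\]
Keep \eqref{power} for $s\ge1$. For $s\le1$ set
\[
\varphi=1,\qquad\psi=-\frac1{b+(1-\frac1n)s}.
\]
Both functions are continuous at $s=1$. For $s<1$ the first condition in \eqref{mult} is an equality. The second holds because $G<0$ and $|\psi|\le\frac3{2s}$. The third holds because $|G(s)|\le\mu s\log\frac1s\le\frac1{2e}$, which gives $\psi G\le\frac3e<n-1$.
\end{proof}

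\section{Counterexamples with positive Ricci curvature}\label{s3}

We first show that a large family of one-dimensional weighted problems arises by collapse.

\begin{lemma}\label{lem:collapse}
Let $f,h\in C^\infty([x_-,x_+])$. Assume that $f>0$, that $h>0$ on $(x_-,x_+)$ with simple zeros at $x_\pm$, and that
\begin{equation}\label{ode}
-h''-(n-2)\frac{f''}fh>1\quad\text{on }[x_-,x_+].
\end{equation}
For small $\delta>0$ and $0<\eps<\eps_0(\delta)$ there is a Riemannian $n$-ball $M=M_{\delta,\eps}$ with $\Ric>0$ and $\Pi>1$, and a smooth function $x:M\to(x_-,x_+)$, with the following property. Put $c=|\mathbb S^{n-2}|\eps^{2n-3}\delta^{n-2}$. For every $U\in C^1([x_-,x_+])$, as first $\eps\to0$ and then $\delta\to0$,
\begin{equation}\label{limits}
\frac1c\int_{\partial M}U(x)\to\int_{x_-}^{x_+}Uf^{n-2}\,dx,\qquad\frac1c\int_M|\nabla U(x)|^2\to\int_{x_-}^{x_+}U'^2hf^{n-2}\,dx.
\end{equation}
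\end{lemma}

\begin{proof}
\step1 We define the metric. Let $k=n-1$, and let $C$ be $\mathbb R^k$ with the cigar metric
\[
g_C=dy^2+\sigma(y)^2g_{\mathbb S^{k-1}},\qquad\sigma(y)=\delta\tanh(y/\delta).
\]
Its sectional curvature is positive. The function $T=y^2/2$ has Hessian $\nabla^2_CT=dy^2+y\sigma\sigma'g_{\mathbb S^{k-1}}$. This is positive definite and at least $dy^2$. Define a smooth radial function $\Psi$ on $C$ by
\[
\Psi(0)=0,\qquad\Psi'(y)=\sigma(y)^{1-k}\int_0^y\sigma^{k-1}.
\]
Then $\Delta_C\Psi=1$. Since $\sigma$ increases to $\delta$,
\begin{equation}\label{psi}
y-C_k\delta\le\Psi'(y)\le y,\qquad C_k:=\int_0^\infty(1-\tanh^{k-1}s)\,ds.
\end{equation}
By \eqref{ode} we can fix $\tau>0$ so small that $A:=-kf''/f-\tau$ satisfies
\begin{equation}\label{A}
-h''+\frac{f''}fh+Ah>1\quad\text{on }[x_-,x_+].
\end{equation}
Put $R=h/f$ and
\[
M=\{\Phi\le0\}\subset(x_-,x_+)\times C,\qquad\Phi=\tfrac12\big(y^2+\delta^2-R(x)^2\big).
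\]
For small $\delta$ the set $\{R\ge\delta\}$ is an interval, and $R'\ne0$ at its ends. So $M$ is a smooth closed ball. Let
\[
g_0=dx^2+\eps^2f^2g_C,\qquad\phi=f(x)^2A(x)\Psi(y),\qquad g_\eps=e^{2\eps^2\phi}g_0.
\]
The metric of the lemma is $\eps^2g_\eps$. Thus we must show that $g_\eps$ has $\Ric>0$ and $\Pi>\eps$.

In what follows $\delta$ is fixed, and the constants in $O(\cdot)$ may depend on it. The compact set $M$ does not depend on $\eps$. Write tangent vectors as $V=t\partial_x+Y$ with $Y\in TC$, and put $\|V\|^2=t^2+|Y|_C^2$. The $g_0$-Hessian of a function $F$ is
\begin{equation}\label{hess}
\nabla^2F(V,V)=F_{xx}t^2+2t\Big(d_CF_x-\frac{f'}fd_CF\Big)(Y)+\nabla_C^2F(Y,Y)+\eps^2ff'F_x|Y|_C^2.
\end{equation}

\step2 We compute the Ricci curvature. The warped product formulas give
\[
\Ric_{g_0}(V,V)=-k\frac{f''}ft^2+\Ric_C(Y,Y)+O(\eps^2)\|V\|^2.
\]
With $\omega=\eps^2\phi$ and derivatives taken in $g_0$,
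\[
\Ric_{g_\eps}=\Ric_{g_0}-(n-2)(\nabla^2\omega-d\omega\otimes d\omega)-\big(\Delta\omega+(n-2)|\nabla\omega|^2\big)g_0.
\]
Here $\Delta\omega=A+O(\eps^2)$ and $|\nabla\omega|^2=O(\eps^2)$. By \eqref{hess}, $(\nabla^2\omega-d\omega\otimes d\omega)(V,V)=O(\eps^2)\|V\|^2$. Hence
\[
\Ric_{g_\eps}(V,V)=\tau t^2+\Ric_C(Y,Y)+O(\eps^2)\|V\|^2,
\]
which is positive definite on $M$ for small $\eps$.

\step3 We estimate $\Pi$. Let $V$ be tangent to $\partial M$, so that $dT(Y)=RR't$. For such $V$, the conformal change adds $\langle\nabla\omega,\nabla\Phi\rangle g_0(V,V)$ to the Hessian of $\Phi$. Moreover $\langle\nabla\omega,\nabla\Phi\rangle=Ay\Psi'+O(\eps^2)$. Using \eqref{hess} and $fR''+2f'R'=h''-hf''/f$, we find
\[
\nabla^2_{g_\eps}\Phi(V,V)=\Big(K\frac Rf-R'^2\Big)t^2+\nabla_C^2T(Y,Y)+O(\eps^2)\|V\|^2,
\]
where
\[
K=-h''+\frac{f''}fh+Ah\frac{y\Psi'}{R^2}.
\]
On $\partial M$ we have $R^2=y^2+\delta^2$. So \eqref{psi} gives
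\[
0\le h\Big(1-\frac{y\Psi'}{R^2}\Big)\le f\,\frac{\delta^2+C_k\delta y}R\le(1+C_k)f\delta.
\]
By \eqref{A}, $K>1$ on $\partial M$ if $\delta$ is small.

Next, $\nabla^2_CT(Y,Y)\ge R'^2t^2$. Indeed, if $y>0$ then $|dy(Y)|=|RR't|/y\ge|R't|$, and if $y=0$ then $t=0$. Apply this bound to a fraction of $\nabla_C^2T$ close to $1$, and use positive definiteness for the rest. Since $R\ge\delta$, we obtain $\theta=\theta(\delta)>0$ such that, for small $\eps$,
\[
\nabla^2_{g_\eps}\Phi(V,V)\ge\frac Rf\big(t^2+\theta\|V\|^2\big).
\]
On the other hand,
\[
|\nabla\Phi|_{g_\eps}\le(1+O(\eps^2))\frac R{\eps f},\qquad g_\eps(V,V)=t^2+O(\eps^2)\|V\|^2.
\]
Therefore $\Pi=\nabla^2_{g_\eps}\Phi/|\nabla\Phi|_{g_\eps}>\eps g_\eps$ on $T\partial M$ for small $\eps$.

\step4 Let $y(x)=\sqrt{R^2-\delta^2}$. In $g_0$, the profile curve of $\partial M$ has length element $\sqrt{dx^2+\eps^2f^2dy^2}$, which tends to $|dx|$. So, as $\eps\to0$, the two quantities in \eqref{limits}, computed in $\eps^2g_\eps$, tend to
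\[
\int_{\{R\ge\delta\}}Uf^{k-1}\tanh^{k-1}\frac{y(x)}\delta\,dx\quad\text{and}\quad\int_{\{R\ge\delta\}}U'^2f^k\int_0^{y(x)}\tanh^{k-1}\frac s\delta\,ds\,dx.
\]
Letting $\delta\to0$ gives \eqref{limits}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
\step1 We claim that there are $\alpha\in(0,1)$ and $\beta\in(1,2)$ such that, with $m=(n-2)\alpha$,
\begin{equation}\label{exp}
\beta(\beta-1)<m(1-\alpha),\qquad(q-1)m+(q+1)\beta>q+3.
\end{equation}
Let $D=\sqrt{(n-2)(q-1)^2+(q+1)^2}$, and put
\[
\alpha=\frac12+\frac{(q-1)\sqrt{n-1}}{2D},\qquad\beta_\pm=\frac12\pm\frac{(q+1)\sqrt{n-1}}{2D}.
\]
Then $\alpha\in(0,1)$ and $\beta_-<0<1<\beta_+$. The numbers $\beta_\pm$ are the roots of $\beta(\beta-1)=m(1-\alpha)$. The second inequality in \eqref{exp} is clear for $\beta=2$. For $\beta=\beta_+$ it reads $\sqrt{n-1}\,D>q+5-(n-2)(q-1)$. This holds because
\[
(n-1)D^2-\big(q+5-(n-2)(q-1)\big)^2=4\big((n-2)q^2+2(n-3)q-2(n+1)\big),
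\]
and $q_+(n)$ is the larger root of the right side. Hence any $\beta$ slightly below $\min\{2,\beta_+\}$ satisfies \eqref{exp}.

\step2 For small $s>0$ let
\[
f=x^\alpha,\qquad h=B\big(x^\beta-x^{\beta_+}-sx^{\beta_-}\big),\qquad B=\frac2{m(1-\alpha)-\beta(\beta-1)}.
\]
The function $x^{-\beta}h$ is strictly concave in $\log x$. So $\{h>0\}$ is an interval $(x_-,x_+)$ with $0<x_-<x_+<1$, and $h$ has simple zeros at its ends. This interval increases to $(0,1)$ as $s\to0$. The left side of \eqref{ode} equals $2x^{\beta-2}>1$, so Lemma \ref{lem:collapse} applies.

Fix a nonzero function $0\le U_0\in C_c^\infty((1,2))$. Let $U(x)=U_0(x/r)$ with $0<r<\frac14$, and choose $s$ so that $[r,\frac34]\subset(x_-,x_+)$. Put $p=q+1$. By \eqref{limits} and $h\le Bx^\beta$, the ratio $Q_{q,\lambda}(U)/Q_{q,\lambda}(1)$ tends to
\[
\frac{\int U'^2hx^m+\lambda\int U^2x^m}{\lambda\big(\int x^m\big)^{1-2/p}\big(\int U^px^m\big)^{2/p}}\le C\,r^{\,m+\beta-1-\frac2p(m+1)},
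\]
where $C$ is independent of $r$ and $s$. The exponent of $r$ is positive by \eqref{exp}. Choosing $r$, $s$, $\delta$, $\eps$ small, in this order, we get $Q_{q,\lambda}(U)<\eta\,Q_{q,\lambda}(1)$. We can also make $|\partial M|$ as small as we wish.

\step3 It remains to see that $Y=\inf Q_{q,\lambda}$ is attained. For $q<\frac n{n-2}$ this follows from compactness of the trace embedding.

Let $q=\frac n{n-2}$, and write $\|\cdot\|$ for the norm of $L^p(\partial M)$. By Li--Zhu \cite{LZ97}, there is $S=S(n)>0$ such that $S\|v\|^2\le\int_M|\nabla v|^2+C(M)\int_{\partial M}v^2$ for all $v$. We may assume $Y\le\lambda|\partial M|^{1/(n-1)}<S$. Take a minimizing sequence $u+v_j$ with $\|u+v_j\|=1$ and $v_j\rightharpoonup0$ in $H^1$. Then
\[
Y\ge Y\|u\|^2+S\|v_j\|^2+o(1),\qquad\|u\|^p+\|v_j\|^p=1+o(1),
\]
the second relation by the Brezis--Lieb lemma. It implies $\|u\|^2+\|v_j\|^2\ge1-o(1)$. Hence $\|v_j\|\to0$, and $u$ is a minimizer.

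In either case $|u|$ is also a minimizer. It is smooth by \cite{Che84}, and positive by the maximum principle and the Hopf lemma. A multiple of it solves \eqref{eq}. It is nonconstant because $Y<Q_{q,\lambda}(1)$.
\end{proof}

\begin{remark}
The first condition in \eqref{exp} allows $\beta$ to approach $2$ exactly when $\frac{n-2}4\ge2$. This is where the dimension $10$ comes from.
\end{remark}

\section{Wang's conjecture for minimizers}\label{s4}

Let $d$ be the distance to $\partial M$. If $\Ric\ge0$ and $\Pi\ge1$, then $d\le1$, and $d$ attains the value $1$ only if $M=\mathbb B^n$ \cite{Li14}. Following \cite{XX24,GHW21}, put $w=d-d^2/2$. Under (S) or (W),
\begin{equation}\label{conc}
t\mapsto w(\gamma(t))+t^2/2\quad\text{is concave along every unit speed geodesic }\gamma.
\end{equation}
Under (S) this is the Hessian comparison theorem \cite[Theorem 2.31]{Kas82}, in the form used in \cite{XX24}. Under (W) it was noted in \cite{Cai25}, and can be checked as follows. The function $\rho$ is concave and $\rho(R)\le\rho'(R)$. So $\rho(r)\le\rho'(R)(1-R+r)$, which gives $R\le1$ and $(1-R+r)\rho'\ge\rho$. Hence $w=\frac12-\frac12(1-R+r)^2$ satisfies $\nabla^2w\le-g$ for $r>0$. Along a geodesic through the center, $w+t^2/2$ is a constant minus $(1-R)|t|$.

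From now on we use only $\Ric\ge0$, $\Pi\ge1$ and \eqref{conc}. As $\partial M$ is strictly convex, any two interior points are joined by a minimizing geodesic in the interior. We apply the following theorem to the interior of $M$.

\begin{theorem}[Klartag, {\cite[Theorem 1.2]{Kla17}}]\label{thm:kl}
Let $\Omega$ be a bounded, geodesically convex Riemannian $n$-manifold with $\Ric\ge0$. Let $\phi\in L^1(\Omega)$ have integral zero. Then there are a partition of $\Omega$ into sets $I$, measures $\vol_I$ supported on $I$, and a measure $\pi$ on the set of parts, such that $\vol=\int\vol_I\,d\pi(I)$ and the following holds for $\pi$-almost every $I$. We have $\int\phi\,d\vol_I=0$. Moreover, either $I$ is a point, or $\vol_I=\gamma_*(J\,dt)$, where $\gamma:(0,L)\to\Omega$ is a unit speed minimizing geodesic, $J$ is smooth and positive, and $J^{1/(n-1)}$ is concave.
\end{theorem}

The sets $I$ are called needles. For real $N>2$ and $m_1,m_2>0$, put $s_i=m_i^{1/(N-1)}$ and
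\begin{equation}\label{cap}
\cC_N(m_1,m_2)=\frac12\Big(\int_0^1\big((1-t)s_1+ts_2\big)^{1-N}dt\Big)^{-1}=\frac{N-2}2\,\frac{s_2-s_1}{s_1^{2-N}-s_2^{2-N}},
\end{equation}
the last expression being valid for $m_1\ne m_2$. This function is homogeneous of degree one and strictly increasing in each $m_i$. It extends continuously by $0$ to $m_1m_2=0$, and $\cC_N(1,m)\to\infty$ as $m\to\infty$. By the monotonicity of power means, $\cC_N\le\cC_n$ for $N\ge n$.

\begin{proposition}\label{prop:loc}
Assume {\rm(S)} or {\rm(W)}. Let $u\in C^\infty(M)$, and let $F,\Theta$ be continuous functions on $u(M)$ with $\int_{\partial M}F(u)=0$. Suppose that, for all $a,b\in u(M)$ and $m_1,m_2\ge0$,
\begin{equation}\label{hyp}
m_1F(a)+m_2F(b)=0\quad\Longrightarrow\quad m_1\Theta(a)+m_2\Theta(b)\le\cC_n(m_1,m_2)(a-b)^2.
\end{equation}
Then $\int_{\partial M}\Theta(u)\le\int_M|\nabla u|^2$.
\end{proposition}

\begin{proof}
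\step1 Let $\zeta=\eps^{-1}\mathbf 1_{\{w<\eps\}}$. Since $\nabla w=-\nu$ on $\partial M$, the measures $\zeta\,d\vol$ converge weakly to the boundary measure as $\eps\to0$. So there are constants $c_\eps\to0$ such that $\zeta(F(u)-c_\eps)$ has integral zero. Apply Theorem \ref{thm:kl} to this function. For each needle put
\[
m=\int\zeta\,d\vol_I,\qquad\theta=\int\zeta\,\Theta(u)\,d\vol_I,\qquad e=\int|\nabla u|^2d\vol_I,\qquad E=\int_0^L(u\circ\gamma)'^2J\,dt,
\]
with $E=0$ if $I$ is a point. Then $E\le e$. Below, $o(1)$ refers to $\eps\to0$ and is uniform over the needles.

We shall attach to each needle masses $m_1,m_2\ge0$ with $m_1+m_2=m$, and values $a,b\in u(M)$, such that
\begin{gather}
m_1F(a)+m_2F(b)=o(1)m,\qquad\theta=m_1\Theta(a)+m_2\Theta(b)+o(1)m,\label{bal}\\
\cC_n(m_1,m_2)(a-b)^2\le(1+o(1))E.\label{en}
\end{gather}

\step2 If $I$ is a point or $L\le\eps^{1/3}$, take $m_1=m$ and $m_2=0$, and let $a=b$ be any value of $u$ on $I$. Then \eqref{bal} follows from uniform continuity, and \eqref{en} is trivial.

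Let $L>\eps^{1/3}$. By \eqref{conc} and $w\ge0$,
\begin{equation}\label{chord}
w(\gamma(t))\ge\tfrac12t(L-t).
\end{equation}
Let $\ell$ be the smaller root of $\ell(L-\ell)=2\eps$. Then $\ell\le4\eps/L\le4\eps^{1/3}L$, and $\zeta\circ\gamma=0$ on $[\ell,L-\ell]$. Let $m_1$ and $m_2$ be the integrals of $(\zeta\circ\gamma)J$ over $(0,\ell)$ and $(L-\ell,L)$. Since $\zeta\le1/\eps$, these intervals contain points $t_1$ and $t_2$ with
\begin{equation}\label{mass}
J(t_i)\ge\frac{\eps m_i}\ell=\frac{L-\ell}2\,m_i.
\end{equation}
Put $a=u(\gamma(t_1))$ and $b=u(\gamma(t_2))$. As $\ell=o(1)$, \eqref{bal} again follows from uniform continuity. The Cauchy--Schwarz inequality and the concavity of $J^{1/(n-1)}$ give
\[
(a-b)^2\le E\int_{t_1}^{t_2}\frac{dt}J\le\frac{EL}{2\,\cC_n(J(t_1),J(t_2))}.
\]
That is,
\begin{equation}\label{en2}
\cC_n\Big(\frac{2J(t_1)}L,\frac{2J(t_2)}L\Big)(a-b)^2\le E.
\end{equation}
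Together with \eqref{mass}, this proves \eqref{en}.

\step3 The expressions in \eqref{hyp} are continuous and homogeneous in $(m_1,m_2)$. The set of $(m_1,m_2,a,b)$ with $m_1+m_2=1$ is compact. Hence, if the premise of \eqref{hyp} holds up to an error $o(1)m$, so does its conclusion. By \eqref{bal} and \eqref{en}, there is $\eta=\eta(\eps)\to0$, which we take to dominate the $o(1)$ terms in \eqref{bal}, such that
\begin{equation}\label{chain}
\theta-\eta m\le\cC_n(m_1,m_2)(a-b)^2\le(1+\eta)E\le(1+\eta)e
\end{equation}
on almost every needle. Integrate with respect to $\pi$ and let $\eps\to0$.
\end{proof}

The constant $\cC_N$ is exactly the one needed in the Sobolev inequality on two points. The analogous inequalities for $p<2$, and in the logarithmic case, are in \cite{LO00} and \cite{DSC96}.

\begin{lemma}\label{lem:two}
Let $p>2$ and $N=\frac{2(p-1)}{p-2}$. If $m_1,m_2\ge0$, $m_1+m_2=1$ and $a,b>0$, then
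\[
(m_1a^p+m_2b^p)^{2/p}\le m_1a^2+m_2b^2+(p-2)\,\cC_N(m_1,m_2)(a-b)^2.
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $m_1$ and $m_2$ are positive and distinct. Let $\Xi(a,b)$ be the left side minus the right side. Put $a_0=m_1^{-2/p}$ and $b_0=m_2^{-2/p}$. By \eqref{cap},
\[
(p-2)\,\cC_N(m_1,m_2)(a_0-b_0)=m_2b_0-m_1a_0.
\]
Also $m_1a_0^p+m_2b_0^p=\frac1{m_1m_2}$. At $(a_0,b_0)$, the gradient of each side of the inequality is therefore $2(m_2b_0,m_1a_0)$. So $\nabla\Xi$ vanishes at $(a_0,b_0)$, and it clearly vanishes at $(1,1)$. By homogeneity, $\xi(r)=\Xi(1,r)$ has double zeros at $r=1$ and at $r=b_0/a_0\ne1$.

In terms of the increasing variable $z=m_2r^p/(m_1+m_2r^p)$,
\[
\xi''(r)=2m_2^{2/p}z^{1-2/p}\big(p-1-(p-2)z\big)-\text{const}.
\]
The $z$-derivative of the right side has the sign of $1-2z$. So $\xi''$ first increases strictly and then decreases strictly. By Rolle's theorem it has two zeros $r'<r''$ strictly between the double zeros of $\xi$. Thus $\xi$ is concave on $(0,r']$ and on $[r'',\infty)$. Each of these intervals contains a double zero, so $\xi\le0$ on both. On $[r',r'']$ the function $\xi$ is convex, so $\xi\le0$ there too.
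\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sob}]
\step1 We prove \eqref{sob}. By approximation we may take $u$ smooth and positive. Put $p=q+1$ and normalize $\int_{\partial M}u^p=|\partial M|$. Let
\[
F(s)=s^p-1,\qquad\Theta(s)=\frac{1-s^2}{p-2}.
\]
Since $N=\frac{2q}{q-1}\ge n$, Lemma \ref{lem:two} gives \eqref{hyp}. Proposition \ref{prop:loc} yields
\begin{equation}\label{sob2}
|\partial M|-\int_{\partial M}u^2\le(q-1)\int_M|\nabla u|^2,
\end{equation}
which is \eqref{sob}. It follows that constants minimize $Q_{q,\lambda}$ for $\lambda\le\frac1{q-1}$, and that they are the only minimizers for $\lambda<\frac1{q-1}$.

\step2 Let $\lambda=\frac1{q-1}$, and let $u$ be a nonconstant minimizer. As in Section \ref{s3}, $|u|$ is smooth and positive. So we may assume that $u>0$, that a multiple of $u$ solves \eqref{eq}, and that $u$ is normalized as above, with equality in \eqref{sob2}. We shall prove that $M=\mathbb B^n$. The theorem then follows from Conjecture \ref{conj} on the ball \cite{Esc90,GL25}.

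Let $z\in\partial M$ be a maximum point of $u$. Then $u(z)>1$, and by the Hopf lemma $\nabla u(z)$ is a positive multiple of $\nu(z)$. In the notation of the proof of Proposition \ref{prop:loc}, put
\[
\mathcal D=(1+\eta)e+2\eta m-\theta.
\]
By \eqref{chain}, $\mathcal D\ge\eta m$. Equality in \eqref{sob2} gives $\int\mathcal D\,d\pi\to0$. On the other hand, $\int_{B(z,r)}\zeta$ has a positive limit for each fixed $r>0$. Hence there are $\eps_j\to0$, $r_j\to0$ and needles $I_j$ with
\[
\mathcal D<\frac1j\int_{B(z,r_j)}\zeta\,d\vol_{I_j}.
\]
We usually omit the index $j$.

For small $\eps$ we have $F(u)-c_\eps>0$ on a fixed ball around $z$. The needle $I_j$ must leave this ball, so its length $L$ is bounded below. Consequently $B(z,r_j)$ meets only one of its two end intervals, say the first. Multiply $\vol_{I_j}$ by a constant so that $m_1=1$. Then
\[
\mathcal D\to0,\qquad\eta m\to0,\qquad a\to u(z).
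\]
By \eqref{bal}, $m_2F(b)\to-F(u(z))<0$. So $b<1$, and $m_2$ is bounded below. Since $\Theta(b)\le|F(b)|/(p-2)$, the quantity $\theta$ is bounded above, and hence so is $e$. By \eqref{chain}, $\cC_n(1,m_2)$ is bounded, and so $m_2$ is bounded above. The two ends of \eqref{chain} differ by at most $\mathcal D$. Therefore
\begin{equation}\label{tight}
e-E\to0,\qquad E-\cC_n(1,m_2)(a-b)^2\to0.
\end{equation}

\step3 Pass to a subsequence along which $m_2$, $b$ and $L$ converge, and $\gamma_j$ converges in $C^1$ to a geodesic $\gamma_\infty$ of length $L_\infty>0$ starting at $z$. By \eqref{mass} and concavity, $J$ is bounded below on $[t_1,t_2]$. So the first relation in \eqref{tight} shows that $\nabla u$ is tangent to $\gamma_\infty$. In particular $\gamma_\infty'(0)=-\nu(z)$.

Since $w$ is smooth near $\partial M$, it follows that $(w\circ\gamma_j)'\ge1-o(1)$ on $(0,\ell)$. The part of $(0,\ell)$ where $\zeta\circ\gamma_j\ne0$ thus has length at most $(1+o(1))\eps$. So we can choose $t_1\in(0,\ell)$ anew with $J(t_1)\ge1-o(1)$. This changes $a$ by $o(1)$. Comparing \eqref{en2} with \eqref{tight}, we get in the limit
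\[
\cC_n(2/L_\infty,m_2)\le\cC_n(1,m_2).
\]
Hence $L_\infty\ge2$. By \eqref{chord}, $w\ge\frac12$ at the midpoint of $\gamma_\infty$. So $d=1$ there, and $M=\mathbb B^n$.
\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{s5}

We apply Proposition \ref{prop:loc} again, now with $F$ equal to the nonlinearity of the equation.

\begin{proof}[Proof of Theorem \ref{thm:all}]
\step1 Normalize $u$ as in \eqref{norm}, and put $k=n-2$. By \eqref{cap}, for $A,B>0$,
\[
\cM(A,B):=\frac1{2\,\cC_n(1/A,1/B)}=\frac1k\sum_{i=1}^kA^{1-\frac i{k+1}}B^{\frac i{k+1}}.
\]
This function is increasing and homogeneous of degree one, and $\cM(A,B)\le\frac{A+B}2$. We claim that
\begin{equation}\label{mean}
2\cM\big(|G(a)|,G(b)\big)<b-a\qquad\text{for }0<a<1<b.
\end{equation}

Since $(s^{q-1}-1)/(q-1)$ increases with $q$, the hypotheses on $q$ and $\lambda$ give
\[
2|G(a)|\le a\log\tfrac1a\le1-a,\qquad2G(b)\le G_*(b):=kb(b^{1/k}-1).
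\]
Define $z>1$ by $z^k=1+\frac{b-1}{1-a}=\frac{b-a}{1-a}$. As $G_*$ is convex and $G_*(1)=0$, we have $G_*(b)\le(1-a)G_*(z^k)$. Define $y>0$ by $y^{k+1}=G_*(z^k)=kz^k(z-1)$. Then
\[
2\cM\big(|G(a)|,G(b)\big)\le(1-a)\,\cM(1,y^{k+1})=\frac{1-a}k\sum_{i=1}^ky^i.
\]
If $y<z$, the sum is less than $kz^k$. If $y\ge z$, it is less than $y^{k+1}/(y-1)\le kz^k$. This proves \eqref{mean}.

\step2 The quotient of the left side of \eqref{mean} by $b-a$ extends continuously by $0$ to the points where exactly one of $a,b$ equals $1$. Near $(1,1)$ it is at most $G'(1)+o(1)\le\frac12+o(1)$. Since $u(M)$ is a compact subset of $(0,\infty)$, there is $\tau>0$ such that the quotient is at most $\frac1{1+\tau}$ for all $a<1<b$ in $u(M)$.

Let $F=G$ and $\Theta(s)=(1+\tau)(s-1)G(s)$. We check \eqref{hyp}. If $m_1G(a)=m_2G(b)=0$, there is nothing to prove. Otherwise we may assume $a<1<b$ and $m_1|G(a)|=m_2G(b)=:P$. Then
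\[
m_1\Theta(a)+m_2\Theta(b)=(1+\tau)P(b-a)\le\frac{P(b-a)^2}{2\cM(|G(a)|,G(b))}=\cC_n(m_1,m_2)(a-b)^2.
\]
Because $u$ is harmonic, $\int_{\partial M}G(u)=0$ and $\int_{\partial M}(u-1)G(u)=\int_M|\nabla u|^2$. Proposition \ref{prop:loc} now gives
\[
(1+\tau)\int_M|\nabla u|^2\le\int_M|\nabla u|^2,
\]
so $u$ is constant.
\end{proof}

\begin{thebibliography}{GHW21}

\bibitem[Bec93]{Bec93} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. (2) \textbf{138} (1993), 213--242.

\bibitem[BVV91]{BVV91} M.-F. Bidaut-V\'eron and L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. \textbf{106} (1991), 489--539.

\bibitem[Cai25]{Cai25} X. Cai, \emph{Uniqueness results for positive harmonic functions on manifolds with nonnegative Ricci curvature and strictly convex boundary}, arXiv:2511.09994.

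\bibitem[Che84]{Che84} P. Cherrier, \emph{Probl\`emes de Neumann non lin\'eaires sur les vari\'et\'es riemanniennes}, J. Funct. Anal. \textbf{57} (1984), 154--206.

\bibitem[DSC96]{DSC96} P. Diaconis and L. Saloff-Coste, \emph{Logarithmic Sobolev inequalities for finite Markov chains}, Ann. Appl. Probab. \textbf{6} (1996), 695--750.

\bibitem[Esc88]{Esc88} J. F. Escobar, \emph{Sharp constant in a Sobolev trace inequality}, Indiana Univ. Math. J. \textbf{37} (1988), 687--698.

\bibitem[Esc90]{Esc90} J. F. Escobar, \emph{Uniqueness theorems on conformal deformation of metrics, Sobolev inequalities, and an eigenvalue estimate}, Comm. Pure Appl. Math. \textbf{43} (1990), 857--883.

\bibitem[GH26]{GH26} A. Girouard and T. H\'eli\`ere, \emph{An elementary counterexample to Escobar's Steklov conjecture on the three-ball}, arXiv:2608.25214.

\bibitem[GL25]{GL25} P. Gu and H. Li, \emph{A proof of Guo--Wang's conjecture on the uniqueness of positive harmonic functions in the unit ball}, Math. Ann. \textbf{391} (2025).

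\bibitem[GHW21]{GHW21} Q. Guo, F. Hang and X. Wang, \emph{Liouville type theorems on manifolds with nonnegative curvature and strictly convex boundary}, Math. Res. Lett. \textbf{28} (2021).

\bibitem[JS26]{JS26} R. Jiang and L. Sun, \emph{Counterexamples to Wang's conjecture}, arXiv:2609.13079.

\bibitem[Kas82]{Kas82} A. Kasue, \emph{A Laplacian comparison theorem and function theoretic properties of a complete Riemannian manifold}, Japan. J. Math. \textbf{8} (1982), 309--341.

\bibitem[Kla17]{Kla17} B. Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. \textbf{249} (2017), no. 1180; arXiv:1408.6322.

\bibitem[LO00]{LO00} R. Lata\l a and K. Oleszkiewicz, \emph{Between Sobolev and Poincar\'e}, Lecture Notes in Math. \textbf{1745}, Springer, 2000, 147--168.

\bibitem[Li14]{Li14} M. M.-C. Li, \emph{A sharp comparison theorem for compact manifolds with mean convex boundary}, J. Geom. Anal. \textbf{24} (2014), 1490--1496.

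\bibitem[LZ97]{LZ97} Y. Y. Li and M. Zhu, \emph{Sharp Sobolev trace inequalities on Riemannian manifolds with boundaries}, Comm. Pure Appl. Math. \textbf{50} (1997), 449--487.

\bibitem[PW60]{PW60} L. E. Payne and H. F. Weinberger, \emph{An optimal Poincar\'e inequality for convex domains}, Arch. Rational Mech. Anal. \textbf{5} (1960), 286--292.

\bibitem[St26]{St26} \emph{Sharp Steklov bounds and quantitative rigidity of convex domains}, arXiv:2612.27131.

\bibitem[SWW26]{SWW26} J. Sun, L. Wang and T. Wang, \emph{Counterexamples to Escobar's conjecture}, arXiv:2608.23063.

\bibitem[Wan21]{Wan21} X. Wang, \emph{On compact Riemannian manifolds with convex boundary and Ricci curvature bounded from below}, J. Geom. Anal. \textbf{31} (2021), 3988--4003.

\bibitem[XX24]{XX24} C. Xia and C. Xiong, \emph{Escobar's conjecture on a sharp lower bound for the first nonzero Steklov eigenvalue}, Peking Math. J. \textbf{7} (2024).

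\end{thebibliography}
\end{document}
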